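\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumptions}[theorem]{Assumptions}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\XX}{\mathscr X}
\newcommand{\CC}{\mathscr C}
\newcommand{\UU}{\mathscr U}
\newcommand{\RR}{\mathscr R}
\newcommand{\OO}{\mathscr O}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}
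\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Zero-cycles on intersections of two quadrics]
{Zero-cycles on intersections of two quadrics over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field and $Z$ a smooth complete intersection of two quadrics over $K$ of dimension at least 2. We show that the Chow group $A_0(Z)$ of zero-cycles of degree zero is finite. If the dimension of $Z$ is at least 4, then we compute this group from the real points of $Z$. We do not assume that $Z$ has a rational point or that $K$ is totally imaginary. We also show that the Chow group of one-cycles on a quadric fibration over a curve over $K$ is finitely generated.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective variety over a field $K$. For $j\geq 0$, let $CH_j(X)$ be the Chow group of cycles of dimension $j$ and let $A_0(X)\subset CH_0(X)$ be the kernel of the degree. Suppose that $K$ is a number field and $X$ is smooth. Conjectures going back to Swinnerton-Dyer and Bass predict that the groups $CH_j(X)$ are finitely generated. For a geometrically rational variety the group $A_0(X)$ is torsion, and hence it is expected to be finite.

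Let $Z$ be a smooth complete intersection of two quadrics over $K$ with $\dim(Z)\geq 2$. Then $Z$ is geometrically rational. If $\dim(Z)=2$, then the finiteness of $A_0(Z)$ was proved in (\cite{CT}, cf.\ \cite{Bl}). Suppose that $Z$ has a rational point. Then $Z$ is birational to a quadric fibration over $\PP^1$ (\cite[\S 3]{CSS}). For a quadric fibration $X$ over a curve, the finite generation of $CH_0(X)$ was proved in (\cite{Gr}) if $\dim(X)=2$, in (\cite{CTSk}, \cite{PS}) if $\dim(X)=3$, and in (\cite{Su}) if $\dim(X)\geq 4$ and $K$ is totally imaginary. These results do not apply if $\dim(Z)\geq 3$ and $Z$ has no rational point, or if $\dim(Z)\geq 4$ and $K$ has a real place. As far as we know, the finiteness of $A_0(Z)$ was open in general in both cases, already for $K=\Q$.

Our aim is the following result (see \ref{finite}, \ref{exact}).

\begin{theorem}
Let $K$ be a number field and $Z$ a smooth complete intersection of two quadrics over $K$ with $\dim(Z)\geq 2$. Then $A_0(Z)$ is finite. If $\dim(Z)\geq 4$, then
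$$A_0(Z)\simeq \bigoplus_v(\Z/2)^{s_v-1},$$
where $v$ runs over the real places of $K$ with $Z(K_v)\neq\emptyset$ and $s_v$ is the number of connected components of $Z(K_v)$.
\end{theorem}

The group $CH_0(Z)$ is a direct summand of the group of \emph{one}-cycles on the total space of the pencil of quadrics through $Z$. The finiteness above is thus a consequence of the following (see \ref{onecycles}).

\begin{theorem}
Let $K$ be a number field, $C$ a smooth projective geometrically integral curve over $K$ and $X\to C$ a quadric fibration. Then $CH_0(X)$ and $CH_1(X)$ are finitely generated. If $\dim(X)\leq 5$, then all the Chow groups of $X$ are finitely generated.
\end{theorem}

Let us describe the proofs. Both theorems are reduced to a statement on zero-cycles on the scheme $Y\to C$ of lines in the fibres of $X\to C$ (\ref{main}). For a pencil of quadrics, $Y$ is birational to the symmetric square of $Z$; this was used by Creutz and Viray (\cite{CV}) to study quadratic points on $Z$. Let $F=K(C)$ and let $q$ be a quadratic form defining the generic fibre of $X$. As in (\cite{CTSk}), a zero-cycle on $Y$ which is trivial on $C$ gives a function $\lambda\in F^*$, and one has to write $\lambda$ as a product of norms from extensions over which $q$ has Witt index at least 2. When $F$ has no orderings, we do this in \S\ref{norms}, starting from the theorem of Suresh (\cite{Su}) on symbols in $H^3(F,\Z/2)$. There is an obstruction only if $\dim(q)\leq 6$, and a theorem of Kato (\cite{Kato}) shows that it takes finitely many values modulo constants. When $F$ has orderings, we move the cycle away from the real points of $C$ and adjoin a root of $T^2-g^2(1+\lambda)T+\lambda$. Here $g\in K^*$ is close to $0$ at the real places and close to $1$ at the bad finite places. The first condition removes the orderings, and the second ensures that no new obstruction appears (\ref{nonreal}).

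\section{Preliminaries}

Fields are of characteristic zero, except for residue fields of valuations and of arithmetic schemes. We write $H^3(F)$ for $H^3(F,\Z/2)$. By a \emph{function field} we mean the function field $F$ of a smooth projective integral curve $C$ over a number field. We say that $F$ is \emph{non-real} if it has no orderings. By the Artin--Lang theorem, this holds if and only if $C$ has no real points. A closed point is called \emph{imaginary} if its residue field is a totally imaginary number field. Thus, if $F$ is non-real, then every closed point of $C$ is imaginary.

Let $q$ be a regular quadratic form of dimension $n$ over a field $F$ and let $i(q)$ be its Witt index. Let $\OG(r,q)$ be the variety of totally isotropic subspaces of dimension $r$. If $n\geq 2r+1$, then it is a geometrically integral projective homogeneous variety, and it is rational when $i(q)\geq r$. Let $N_r(q)$ be the subgroup of $F^*$ generated by the groups $N_{L/F}(L^*)$, where $L/F$ is finite and $i(q_L)\geq r$. For every finite extension $L/F$ we have $N_{L/F}(N_r(q_L))\subset N_r(q)$.

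Let $A$ be the even Clifford algebra of $q$ and $E$ its centre. Then $E=F$ if $n$ is odd, and $E$ is the discriminant algebra of $q$ if $n$ is even. The class of $A$ in $\Br(E)$ is the image of the Clifford invariant $c(q)\in\Br(F)$. If $q=\langle a_1,\dots,a_n\rangle$, then $c(q)$ is a sum of quaternion symbols with entries in $\{-1,a_1,\dots,a_n\}$. If the anisotropic part of $q$ has dimension at most 2, then $A$ is split (\cite[Ch.\ V]{Lam}). We put
$$R(q)=\{\lambda\in F^*\mid (\lambda)\cdot c(q)=0\in H^3(E)\}.$$

We use the following known facts.

\begin{enumerate}
\item[F1)] For a central simple algebra $D$ over $F$, the group $\Nrd(D^*)$ is generated by the norms from the finite splitting fields of $D$.
\item[F2)] If $\varphi\in I^2(F)$, $\dim(\varphi)\leq 6$ and $(\lambda)\cdot c(\varphi)=0$, then $\lambda\varphi\simeq\varphi$. Indeed $\langle 1,-\lambda\rangle\otimes\varphi$ lies in $I^4(F)$ (\cite{OVV}) and hence is hyperbolic by the Arason--Pfister theorem.
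\item[F3)] If $\varphi$ is an Albert form of a biquaternion algebra $D$, then the group of similarity factors of $\varphi$ is $F^{*2}\Nrd(D^*)$. If $\varphi$ is isotropic, then the index of $D$ is at most 2 (\cite[\S 16.A]{KMRT}).
\item[F4)] For a smooth projective quadric $Q$ of positive dimension, the degree $CH_0(Q)\to\Z$ is injective (\cite{Sw2}, \cite{Ka1}). The Chow groups of $Q$ in codimension at most 3 have finite torsion and hence are finitely generated (\cite{Ka1}, \cite{Ka2}).
\end{enumerate}

\begin{theorem}\label{suresh}
{\rm(\cite{Su})} Let $F$ be a non-real function field, $q$ a regular form over $F$ of dimension at least 5 and $\lambda\in F^*$. Then $\langle 1,-\lambda\rangle\otimes q$ is isotropic.
\end{theorem}

\begin{proof}
Let $k$ be the field of constants of $F$. By (\cite[Theorem 7.7]{Su}), a class in $H^3(F)$ which vanishes over $F\otimes_kk_v$ for every real place $v$ of $k$ is a symbol. By (\cite[Proposition 8.2]{Su}), the assertion holds for any field with ${\rm cd}_2\leq 3$ for which $H^3$ consists of symbols. The cohomological dimension of a field without orderings does not change on adjoining $\sqrt{-1}$ (\cite{Se}). Hence ${\rm cd}_2(F)\leq 3$ and ${\rm cd}_2(F\otimes_kk_v)\leq 1$ for $v$ real, and the two results apply.
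\end{proof}

\begin{lemma}\label{fibre}
Let $k$ be a totally imaginary number field and $q$ a regular form over $k$ of dimension $n\geq 2r+1$, $r\geq 1$. Then the degree $CH_0(\OG(r,q))\to\Z$ is injective.
\end{lemma}

\begin{proof}
Every form of dimension 5 over $k$ is isotropic. Hence $q$ is the sum of $r-1$ hyperbolic planes and a form $q'$ of dimension at least 3. Let $Q'$ be the quadric of $q'$. The varieties $\OG(r,q)$ and $Q'$ have points over the same extensions of $k$, and they are rational over these extensions. Hence they are stably birational. Since $A_0$ is a stable birational invariant of smooth projective varieties (cf.\ \cite[Example 16.1.11]{Fu}), the lemma follows from F4).
\end{proof}

\begin{lemma}\label{sylow}
Let $k'/k$ be a field extension of even degree. Then there exist an extension $M/k'$ of odd degree and a field $k\subset M_0\subset M$ with $[M:M_0]=2$ and $M=k'M_0$.
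\end{lemma}

\begin{proof}
Let $G$ be the Galois group of a Galois closure of $k'/k$, $H$ the subgroup fixing $k'$ and $P$ a 2-Sylow subgroup of $H$. Since $[G:H]$ is even, $P$ is a proper subgroup of a 2-Sylow subgroup of $G$. Hence $P$ has index 2 in a subgroup $P_0$ of $G$. Let $M$ and $M_0$ be the fixed fields of $P$ and $P_0$. Since $[M:k']$ is odd, $k'$ is not contained in $M_0$.
\end{proof}

\section{Norm groups}\label{norms}

In this section $F$ is a non-real function field and $q$ is a regular form of dimension $n$ over $F$.

Suppose that $q$ is anisotropic, $n\geq 2$ and $x,y$ are non-zero vectors. The restriction of $q$ to a plane containing $x$ and $y$ is $q(y)\langle 1,-e\rangle$ for some $e\in F^*$. Hence
\begin{equation}\label{values}
q(x)/q(y)\ \text{ is a norm from a quadratic extension over which $q$ is isotropic.}
\end{equation}

A tower like the one in the next proof is also used in (\cite[\S 7]{AB}).

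\begin{prop}\label{tower}
Suppose that $n\geq 2r+3$. Let $\mu\in F^*$ and let $\Sigma$ be a finite set of closed points of the curve of $F$ at which $\mu$ is a unit. Then there exist a finite extension $L/F$ with $i(q_L)\geq r$ and $\nu\in L^*$ such that $N_{L/F}(\nu)=\mu$ and $\nu$ is a unit at all the points above $\Sigma$. In particular $N_r(q)=F^*$.
\end{prop}

\begin{proof}
Suppose that $i(q)<r$. Then the anisotropic part of $q$ has dimension at least 5. By (\ref{suresh}) and \eqref{values}, there exist a quadratic extension $L/F$ with $i(q_L)>i(q)$ and $\nu\in L^*$ of norm $\mu$. Let $c\in\Sigma$. If there is only one point above $c$, then $\nu$ is a unit there. If there are two, then the orders of $\nu$ at these points are opposite. Let $\sigma$ be the non-trivial automorphism of $L/F$. By weak approximation, there is $w\in L^*$ such that $\nu w/\sigma(w)$ is a unit at all the points above $\Sigma$. This element has norm $\mu$, and we conclude by induction on $r-i(q)$.
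\end{proof}

\begin{lemma}\label{biquaternion}
Let $D$ be a biquaternion algebra over $F$ and $\lambda\in F^*$. If $(\lambda)\cdot[D]=0$, then $\lambda\in\Nrd(D^*)$.
\end{lemma}

\begin{proof}
Let $\varphi$ be an Albert form of $D$. By F2) and F3), $\lambda\in a^2\Nrd(D^*)$ for some $a\in F^*$. By (\ref{tower}), $a=N_{L/F}(\nu)$ with $\varphi_L$ isotropic. Then $D_L$ is split by an extension of $L$ of degree at most 2, and $\nu^2$ is a norm from that extension. Hence $a^2\in\Nrd(D^*)$ by F1).
\end{proof}

For the next two lemmas, suppose that $n=6$, that $q$ is anisotropic and that $E$ is a field. Then $A$ is a central simple algebra of degree 4 over $E$, its canonical involution $\tau$ is unitary and $\Spin(q)=\SU(A,\tau)$ (\cite[\S 15.D]{KMRT}). Let $N'$ be the subgroup of $F^*$ generated by the norms from the finite extensions $L/F$ such that $A\otimes_FL$ is split over its centre. The use of rational curves on $\SU(A,\tau)$ below, and their relation to products of symmetric elements, are taken from the work of Chernousov and Merkurjev on $R$-equivalence (\cite{CM1}, \cite{CM2}). We prove what we need.

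\begin{lemma}\label{spin}
Let $u\in\Spin(q)(F)$. Then there exists $u(t)\in\Spin(q)(F(t))$, defined at $t=0$ and $t=1$, with $u(0)=1$ and $u(1)=u$.
\end{lemma}

\begin{proof}
The elements with this property form a subgroup $G_0$. Let $q_5$ be a subform of $q$ of dimension 5. The group $\Spin(q_5)$ is a symplectic group (\cite[\S 15.C]{KMRT}) and hence is a rational variety by the Cayley transform. Thus $\Spin(q_5)(F)\subset G_0$.

By the Cartan--Dieudonn\'e theorem, $u=v_1\cdots v_{2m}$ in the Clifford algebra, for some vectors $v_i$. If $m\leq 2$, then $u\in\Spin(q_5)(F)$ for some $q_5$. Suppose that $m>2$. Choose $q_5$ with $v_1,\dots,v_4$ in its space. By (\ref{suresh}), there are vectors $w_1,w_2$ in this space with $q(w_1)q(w_2)=q(v_1)\cdots q(v_4)$. Then $v_1\cdots v_4=u'w_1w_2$ with $u'\in\Spin(q_5)(F)$. Since $u=u'\cdot w_1w_2v_5\cdots v_{2m}$, the lemma follows by induction on $m$.
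\end{proof}

\begin{lemma}\label{homotopy}
Let $g\in F(t)^*$ be a reduced norm from $A\otimes_FF(t)$. Suppose that $g$ is a unit at $t=0$ and at $t=1$. Then $g(1)/g(0)\in N'$.
\end{lemma}

\begin{proof}
Let $P\in F[t]$ be a monic irreducible polynomial which occurs in $g$, let $\theta$ be a root of $P$ and $M=F(\theta)$. The algebra $A\otimes_FM$ is either simple or a product of two opposite algebras. Let $e$ be the index of its simple factors. For a central division algebra $D$ of degree $e$, the valuation of a reduced norm from $D((x))$ is a multiple of $e$. Hence $e$ divides $\ord_P(g)$.

We claim that there is an extension $M'/M$ of degree $e$ with $A\otimes_FM'$ split. This is clear if $E\otimes_FM$ is not a field. Otherwise the division algebra $D$ underlying $A\otimes_FM$ has a unitary involution which is trivial on $M$ (\cite[Theorem 3.1]{KMRT}). Its symmetric elements span $D$ over $EM$. Hence a general symmetric element $s$ generates a maximal subfield of $D$ over $EM$. The reduced characteristic polynomial of $s$ has coefficients in $M$, and we take $M'=M(s)$.

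For $a=0,1$ we have $P(a)^e=N_{M'/F}(a-\theta)\in N'$. The lemma follows.
\end{proof}

\begin{prop}\label{small}
Suppose that $r\in\{1,2\}$ and $n\geq 2r+1$. Then $R(q)\subset N_r(q)$.
\end{prop}

\begin{proof}
By (\ref{tower}), we may assume that $n\leq 2r+2$. Let $\lambda\in R(q)$.

Suppose $r=1$. We may assume that $q$ is anisotropic. The algebra $A$ is a quaternion algebra over $E$. By F2) applied to its norm form, $\lambda=\Nrd(z)$ for some $z\in A^*$. For $n=3,4$, the even Clifford group of $q$ consists of the elements of $A^*$ with reduced norm in $F^*$ (\cite[\S\S 15.A, 15.B]{KMRT}). Hence $z$ is a product of an even number of vectors, and $\lambda$ is a product of an even number of values of $q$. By \eqref{values}, $\lambda\in N_1(q)$.

Suppose that $r=2$ and either $n=5$, or $n=6$ and $E$ is not a field. Then $q$ is a subform of an Albert form of a biquaternion algebra $D$ of class $c(q)$. Over a splitting field of $D$ this Albert form is hyperbolic, and $q$ has Witt index at least 2. Hence $\lambda\in N_2(q)$ by (\ref{biquaternion}) and F1).

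Suppose that $r=2$, $n=6$ and $E$ is a field. If $q$ is isotropic, then we split off a hyperbolic plane and use the case $r=1$. Thus we assume that $q$ is anisotropic.

We first show that $N'\subset N_2(q)$. Let $L/F$ be a finite extension with $A\otimes_FL$ split and write $E=F(\sqrt d)$. Then $q$ is hyperbolic over $L(\sqrt d)$. Let $L'/L$ be a finite extension in which $d$ is not a square. Then the anisotropic part of $q_{L'}$ is of the form $\langle 1,-d\rangle\otimes\psi$, and $\dim(\psi)$ is odd since the discriminant of $q$ is $d$. Hence its dimension is 2 or 6. Therefore $N_2(q_L)=N_1(q_L)=L^*$ by (\ref{tower}), and $N'\subset N_2(q)$.

We now show that $\lambda\in N'$. Let $G$ be the algebraic group over $F$ of the elements of $A^*$ with reduced norm in $F^*$. By (\ref{biquaternion}) over $E$, we have $\lambda\in\Nrd(G(F))$. For $z\in G$, consider the linear equation
$$z^{-1}s+s\tau(z)^{-1}=1$$
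in the $\tau$-symmetric element $s$. For $z=1$ its only solution is $1/2$. Hence, for $z$ in an open neighbourhood $W$ of 1, it has a unique solution and this solution is invertible. Since $G$ is a connected linear group, $G(F)$ is Zariski dense in $G$ and $G(F)=W(F)W(F)$. Thus it is enough to show that $\Nrd(z)\in N'$ for $z\in W(F)$.

Let $y=z^{-1}s$ and $u=y^{-1}\tau(y)$. Since $y+\tau(y)=1$, we have $u\tau(u)=1$ and $z=s(1+u)$. Since $\Nrd(y)\in F^*$, we have $u\in\SU(A,\tau)(F)$. By (\ref{homotopy}) for $g=\Nrd(1+t(s-1))$, we get $\Nrd(s)\in N'$. In the same way $\Nrd(2)\in N'$. Let $u(t)$ be as in (\ref{spin}). By (\ref{homotopy}) for $g=\Nrd(1+u(t))$, we get $\Nrd(1+u)/\Nrd(2)\in N'$. Hence $\Nrd(z)\in N'$.
\end{proof}

\section{A theorem of Kato}

Let $M$ be a function field with field of constants $k$, and let $\XX$ be a regular proper model of $M$ over the ring of integers of $k$. For a point $x\in\XX$ of codimension one, $\kappa(x)$ is a global field. There is a residue homomorphism $\partial_x:H^3(M)\to\Br(\kappa(x))[2]$, also when ${\rm char}(\kappa(x))=2$, and it is compatible with unramified extensions of discretely valued fields (\cite[\S 1]{Kato}).

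\begin{theorem}\label{kato}
{\rm(\cite[Proposition 1.7, Theorem 0.8 and Corollary, p.~145]{Kato})} Let $\zeta\in H^3(M)$.
\begin{enumerate}
\item For every closed point $P$ of $\XX$, the sum of the local invariants of the classes $\partial_x(\zeta)$, over all $x$ and all the places of $\kappa(x)$ centered at $P$, is zero.
\item If $\partial_x(\zeta)=0$ for all $x$ and $\zeta$ vanishes over $M\otimes_kk_v$ for all real places $v$ of $k$, then $\zeta=0$.
\end{enumerate}
\end{theorem}

We record two standard consequences.

\begin{cor}\label{unramified}
Let $\UU$ be a non-empty open subset of $\XX$. Then there are only finitely many $\zeta\in H^3(M)$ which vanish over $M\otimes_kk_v$ for all real $v$ and satisfy $\partial_x(\zeta)=0$ for all $x\in\UU$ of codimension one.
\end{cor}

\begin{proof}
Let $x_1,\dots,x_m$ be the points of codimension one outside $\UU$. By (\ref{kato}(1)), the invariant of $\partial_{x_i}(\zeta)$ is zero at every regular closed point of $\overline{\{x_i\}}$ which lies on no other $\overline{\{x_j\}}$. By the Hasse principle for $\Br(\kappa(x_i))$, there are finitely many possibilities for $\partial_{x_i}(\zeta)$. By (\ref{kato}(2)), these residues determine $\zeta$.
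\end{proof}

\begin{cor}\label{ranktwo}
Suppose that $M$ is non-real. Let $\zeta\in H^3(M)$. Suppose that $\zeta$ vanishes over the henselization $M_w$ for every valuation $w$ of $M$ with finite residue field. Then $\zeta=0$.
\end{cor}

\begin{proof}
Let $x\in\XX$ be of codimension one, let $y$ be a finite place of $\kappa(x)$ and let $w$ be the composite valuation of rank two. Then $M_w$ is an unramified extension of the henselization of $M$ at $x$, and its residue field is the henselization of $\kappa(x)$ at $y$. Hence $\partial_x(\zeta)$ is trivial at $y$. Since $M$ is non-real, $\kappa(x)$ has no real places, and so $\partial_x(\zeta)=0$. As in (\ref{suresh}), $H^3(M\otimes_kk_v)=0$ for $v$ real. Thus $\zeta=0$ by (\ref{kato}(2)).
\end{proof}

\section{Real places}

Let $K$ be a number field and $V$ a smooth projective geometrically integral variety over $K$. Counting the real points of a zero-cycle in each connected component gives a homomorphism (cf.\ \cite{CTI})
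$$\rho:CH_0(V)\to\bigoplus_{v\ {\rm real}}H_0(V(K_v),\Z/2).$$
The next lemma is a version over number fields of a theorem of Colliot-Th\'el\`ene and Ischebeck over $\R$ (\cite{CTI}). The approximation arguments in its proof are standard in real algebraic geometry.

\begin{lemma}\label{moving}
Suppose that $d=\dim(V)\geq 2$. Let $z$ be a zero-cycle on $V$ with $\rho(z)=0$.
\begin{enumerate}
\item Let $f:V\to C$ be a surjective morphism to a smooth projective curve and $U\subset C$ a non-empty open set. Then $z$ is rationally equivalent to a cycle supported above imaginary points of $U$.
\item If $\deg(z)=0$, then $z$ is rationally equivalent to $x-x'$, where $x$ and $x'$ are imaginary points of even degree over $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma$ be the support of $z$. We first find a smooth complete intersection curve $\Gamma\subset V$ containing $\Sigma$, such that $z$ has an even number of real points, counted with multiplicity, on each component of each $\Gamma(K_v)$.

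Let $v$ be a real place. A finite subset of a connected manifold of dimension at least 2 lies on the standard circle in some coordinate ball. Hence there are smooth functions $\varphi_1,\dots,\varphi_{d-1}$ on $V(K_v)$ whose common zero set is transversal, contains $\Sigma(K_v)$ and consists of one circle in each component of $V(K_v)$ which meets $\Sigma(K_v)$. Embed $V$ in $\PP^N$ and let $s=\sum x_i^2$. By the Weierstrass theorem, the functions $G/s^m$, with $G$ a real form of degree $2m$ and $m\geq 0$, are dense among the smooth functions on $V(K_v)$ in the $C^1$-topology. This remains true if we require $G$ to be divisible by a fixed form of even degree without real zeros. Thus we may require $G$ to vanish at the non-real points of $\Sigma_{K_v}$. Vanishing on $\Sigma(K_v)$ is given by finitely many continuous linear conditions. Hence each $\varphi_j$ is approximated by functions $G_j/s^m$ with $G_j$ vanishing on $\Sigma_{K_v}$. We may take $m$ large and independent of $j$ and $v$. By weak approximation and Bertini's theorem (\cite{KA}), we may choose the $G_j$ over $K$ such that they cut out a smooth geometrically integral curve $\Gamma\supset\Sigma$. By the stability of transversal zero sets, $\Gamma(K_v)$ has one component in each component of $V(K_v)$ which meets $\Sigma(K_v)$. Since $\rho(z)=0$, the curve $\Gamma$ has the required property.

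Let $H$ be a non-zero effective divisor on $\Gamma$ without real points. In case (1), $\Gamma$ dominates $C$ and we take for $H$ the inverse image of an imaginary point of $U$. By the choice of $\Gamma$, the real line bundle defined by $\OO(z)$ on $\Gamma(K_v)$ has a nowhere vanishing continuous section. Since $\Gamma\setminus H$ is affine and contains the compact set $\Gamma(K_v)$, this section can be approximated by algebraic sections on $\Gamma\setminus H$. Hence, for $m$ large, the very ample line bundle $\OO(z+mH)$ has a section over $K_v$ without real zeros.

In case (1), let $T_v\subset\Gamma(\C)$ be the inverse image of $C(K_v)$. It is a compact semi-algebraic set of dimension at most one. Vanishing at a non-real point imposes two independent conditions on a real section. Hence the real sections which vanish at some non-real point of $T_v$ form a semi-algebraic set of positive codimension. Thus the real sections without zeros in $T_v$ form a non-empty open set. By weak approximation, there is a section $\sigma$ over $K$ with no zeros in any $T_v$ and no zeros above $C\setminus U$. Then $\divi(\sigma)-mH$ is the required cycle.

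In case (2), take $m$ even. By Hilbert's irreducibility theorem with approximation (\cite{Ek}), each of the systems $|z+mH|$ and $|mH|$ contains a closed point without real places. Their difference is equivalent to $z$.
\end{proof}

For the rest of this section and in the next section, we make the following assumptions.

\begin{assumptions}\label{assumptions}
$C$ is a smooth projective geometrically integral curve over the number field $K$, $F=K(C)$, $U\subset C$ is a non-empty open set and $q=\langle a_1,\dots,a_n\rangle$ with $a_i\in\OO(U)^*$.
\end{assumptions}

We allow $U=C$. Choose a finite set $S$ of finite places of $K$ and a smooth projective model $\CC$ of $C$ over the ring $O_S$ of $S$-integers such that \\
$\bullet$ $S$ contains the places above 2 and $O_S$ is a principal ideal domain \\
$\bullet$ the closure $\RR$ of $C\setminus U$ in $\CC$ is \'etale over $O_S$ \\
$\bullet$ the $a_i$ are units on $\UU=\CC\setminus\RR$. \\
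These properties persist when $S$ is enlarged. We say that $\lambda\in F^*$ is \emph{positive} if it is defined and strictly positive at every point of $C(K_v)$ for every real place $v$.

\begin{prop}\label{nonreal}
Let $\lambda\in F^*$ be positive. Suppose that $\lambda$ and $1+\lambda$ are units at the points of $C\setminus U$. Then there exist a non-real extension $L/F$ of degree at most 2, with smooth projective curve $C'$, and $\mu\in L^*$ such that
\begin{enumerate}
\item above each zero or pole $c$ of $\lambda$ there is a point $c'\in C'$ with $\kappa(c')=\kappa(c)$ and $\ord_{c'}(\mu)=\ord_c(\lambda)$, and $\mu$ has no other zeros or poles;
\item if $\lambda\in R(q)$, then $\mu\in R(q_L)$.
\end{enumerate}
\end{prop}

\begin{proof}
If $F$ is non-real, then we take $L=F$ and $\mu=\lambda$. Suppose that $F$ is real. Enlarging $S$, we assume that $\lambda$ and $1+\lambda$ are units at every point of $\RR$. Since the sets $C(K_v)$ are compact, by weak approximation there is $g\in K^*$ such that \\
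$\bullet$ $g^4(1+\lambda)^2<4\lambda$ on $C(K_v)$ for every real place $v$ \\
$\bullet$ $v(g^2-1)>v(16)$ for every $v\in S$. \\
Let $L=F(\mu)$, where
\begin{equation}\label{mu}
\mu^2-g^2(1+\lambda)\mu+\lambda=0 .
\end{equation}
The discriminant of this equation is negative at all the real points of $C$. Hence $L$ is a non-real quadratic extension of $F$.

Let $c\in C$ be a closed point. If $\lambda$ is a unit at $c$, then both roots of \eqref{mu} are units at $c$. If $m=\ord_c(\lambda)\neq 0$, then the Newton polygon shows that the roots lie in the completion of $F$ at $c$ and have orders $m$ and $0$. This proves (1).

Suppose that $\lambda\in R(q)$. Let $M$ be a factor field of $L\otimes_FE$ and $w$ a valuation of $M$ with finite residue field. By (\ref{ranktwo}), it is enough to show that $(\mu)\cdot c(q)$ vanishes over $M_w$. Let $v$ be the finite place of $K$ induced by $w$.

Suppose $v\in S$. Let $\varepsilon=g^2-1$. By \eqref{mu}, $(\mu-1)(\mu-\lambda)=\varepsilon(1+\lambda)\mu$. Hence
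$$(\mu-1)(1-\lambda/\mu)=\varepsilon(1+\lambda),\qquad (1-1/\mu)(\mu/\lambda-1)=\varepsilon(1+1/\lambda).$$
One of $\lambda$ and $1/\lambda$ is integral at $w$, and $w(\varepsilon)>2w(4)$. Hence one of the four factors on the left hand sides has valuation greater than $w(4)$. By Hensel's lemma, $\mu$ or $\mu/\lambda$ is a square in $M_w$. Since $(\lambda)\cdot c(q)$ vanishes over $M$, in either case $(\mu)\cdot c(q)$ vanishes over $M_w$.

Suppose $v\notin S$. Since the residue field of $w$ is finite of odd characteristic, a quaternion symbol whose entries are units is trivial over $M_w$. Let $P$ be the centre of $w$ on $\CC$. If $P\in\UU$, then the $a_i$ are units at $w$ and $c(q)$ vanishes over $M_w$. Suppose that $P\in\RR$ and let $\pi$ be a prime defining $\RR$ at $P$. Each $a_i$ is a unit times a power of $\pi$. Hence $c(q)=(u,\pi)$ over $M_w$ for some unit $u$. Further $\lambda$ and $1+\lambda$ are units at $w$. By \eqref{mu}, $w(\mu)=0$ if $w(g)\geq 0$, and $w(\mu)=\pm w(g^2)$ if $w(g)<0$. Thus $\mu$ is a unit times a square, and $(\mu)\cdot(u)\cdot(\pi)=0$ over $M_w$.
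\end{proof}

\section{Main theorem}

We keep the assumptions \ref{assumptions}. Let $r\geq 1$ with $n\geq 2r+1$, and let $Y\to U$ be the scheme of totally isotropic subspaces of dimension $r$ for $q$. It is smooth and projective over $U$, and its fibre at $c$ is $\OG(r,q_c)$. Let $V$ be a smooth projective variety with a morphism $f:V\to C$ such that $f^{-1}(U)=Y$ is dense in $V$. Put
$$B=\ker(\rho)\cap\ker\big(f_*:CH_0(V)\to CH_0(C)\big).$$
By the Mordell--Weil theorem, $CH_0(V)/B$ is finitely generated.

Let $D$ be the group of $\lambda\in F^*$ such that $\divi(\lambda)=f_*(z)$ for some zero-cycle $z$ on $V$ supported above imaginary points of $U$. By (\ref{fibre}), the class of $z$ depends only on $\lambda$. This gives a homomorphism
$$\theta:D\to B.$$
It is trivial on $K^*$, and it is surjective by (\ref{moving}(1)). An element of $D$ has constant sign on each component of each $C(K_v)$. Hence the subgroup $D_+$ of positive elements has finite index in $D$.

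\begin{lemma}\label{index}
The subgroup $K^*(D_+\cap R(q))$ has finite index in $D$.
\end{lemma}

\begin{proof}
Let $D'\subset D$ be the subgroup of elements which are units at the generic points of the closed fibres of $\CC$. Since these fibres are integral and $O_S$ is a principal ideal domain, $D=K^*D'$. Hence it is enough to show that the classes $\zeta=(\lambda)\cdot c(q)\in H^3(E)$, for $\lambda\in D'\cap D_+$, form a finite set.

Let $M$ be a factor field of $E$ and $\UU_M$ the normalization of $\UU$ in $M$. Then $\UU_M$ is \'etale over $\UU$ and is an open subset of a regular proper model of $M$. The class $c(q)$ is unramified on $\UU_M$. Let $x\in\UU_M$ be of codimension one. If $x$ lies in a closed fibre, then $\lambda$ is a unit at $x$ and $\partial_x(\zeta)=0$. Suppose that $x$ lies above a closed point $c\in U$. Then $\partial_x(\zeta)=\ord_c(\lambda)\,c(q_c)_{\kappa(x)}$. The integer $\ord_c(\lambda)$ is the degree of a zero-cycle on $\OG(r,q_c)$. If $n\leq 2r+2$, then the even Clifford algebra of $q_c$ is split over the residue field of each point of this cycle, and $\partial_x(\zeta)=0$ by restriction and corestriction.

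Let $k$ be the field of constants of $M$ and $v$ a real place of $k$. By Witt's theorem, the positive function $\lambda$ is a sum of two squares in $M\otimes_kk_v$. By Tsen's theorem, $c(q)$ is of the form $(-1,b)$ over this field. Hence $\zeta$ vanishes over $M\otimes_kk_v$. Thus, for $n\leq 2r+2$, the assertion follows from (\ref{unramified}).
\end{proof}

The lemma is asserted, and will be used, only for $n\leq 2r+2$.

\begin{theorem}\label{main}
With the above notation we have the following.
\begin{enumerate}
\item Suppose that $n\geq 2r+3$. Then $B$ is finite. If $C=\PP^1$, then $B=0$.
\item Suppose that $r\in\{1,2\}$ and $n\geq 2r+1$. Then $CH_0(Y)$ is finitely generated.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\lambda\in D_+$ and let $z$ be a cycle as in the definition of $D$. Multiplying $\lambda$ by the square of a constant, we assume that $1+\lambda$ is a unit at the points of $C\setminus U$. This changes neither $z$ nor the condition $\lambda\in R(q)$. Let $L$, $C'$ and $\mu$ be as in (\ref{nonreal}). Let $U'$, $Y'$ and $V'$ be obtained from $U$, $Y$ and $V$ by the base change $C'\to C$. By (\ref{nonreal}(1)), $z$ is the image of a zero-cycle $z'$ on $Y'$ whose image on $C'$ is $\divi(\mu)$.

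Suppose that $\mu=\prod N_{L_i/L}(\nu_i)$ with $i(q_{L_i})\geq r$. Let $C_i$ be the smooth projective curve of $L_i$. A point of $\OG(r,q)$ over $L_i$ gives a $C'$-morphism $h_i:C_i\to V'$. The cycle
$$z''=\sum_i h_{i*}(\divi(\nu_i))$$
is rationally equivalent to zero on $V'$, and its image on $C'$ is $\divi(\mu)$. Hence the part of $z'-z''$ in each fibre of $V'\to C'$ has degree zero. All the closed points of $C'$ are imaginary. By (\ref{fibre}), the parts in the fibres over $U'$ are rationally equivalent to zero. Pushing forward, we find that $z=0$ in $CH_0(Y)$. If the $\nu_i$ are units above $C\setminus U$, then there are no other parts and $z=0$ in $CH_0(V)$.

Suppose that $n\geq 2r+3$. Since $\mu$ is a unit above $C\setminus U$, the above argument and (\ref{tower}) give $\theta(D_+)=0$. Hence $B$ is finite. If $C=\PP^1$, then each $C(K_v)$ is connected. Hence $D=K^*D_+$ and $B=0$. This proves (1), and also (2) for these values of $n$.

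Suppose that $r\leq 2$ and $n\leq 2r+2$. If $\lambda\in D_+\cap R(q)$, then $\mu\in R(q_L)\subset N_r(q_L)$ by (\ref{nonreal}(2)) and (\ref{small}). Hence $\theta(\lambda)$ vanishes in $CH_0(Y)$. By (\ref{index}), the image of $B$ in $CH_0(Y)$ is finite. Since $CH_0(V)\to CH_0(Y)$ is surjective and $CH_0(V)/B$ is finitely generated, (2) follows.
\end{proof}

\begin{cor}\label{linear}
Let $Y_r\to U$ be the scheme of totally isotropic subspaces of dimension $r\geq 1$ for $q$. If $r\leq 2$ or $n\leq 6$, then $CH_0(Y_r)$ is finitely generated.
\end{cor}

\begin{proof}
If $n<2r$, then $Y_r$ is empty. If $n>2r$, then $r\leq 2$ and (\ref{main}) applies. Suppose that $n=2r$, so that $r\leq 3$. Let $U_E\to U$ be the \'etale double cover given by the discriminant and $q'=\langle a_1,\dots,a_{n-1}\rangle$. Intersecting with the space of $q'$ identifies $Y_r$ with the scheme of totally isotropic subspaces of dimension $r-1$ for $q'$ over $U_E$. We apply (\ref{main}) to each component of $U_E$, over its field of constants, or the Mordell--Weil theorem if $r=1$.
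\end{proof}

\section{Applications}

We now apply (\ref{main}) to quadric fibrations and to intersections of two quadrics.

Let $Q\subset\PP^{n-1}$ be the smooth quadric of a form $q$ over a field $k$. For $0\leq j\leq\dim(Q)$, let $h_j\in CH_j(Q)$ be the class of a linear section of dimension $j$. The universal family gives a homomorphism $CH_0(\OG(j+1,q))\to CH_j(Q)$.

\begin{lemma}\label{generation}
Suppose that $j\leq 1$ or $n\leq 6$. Then $CH_j(Q)$ is generated by $h_j$ and the image of $CH_0(\OG(j+1,q))$.
\end{lemma}

\begin{proof}
This is clear for $j=0$ and for $j=\dim(Q)$.

Suppose that $j=1$ and $\dim(Q)\geq 2$. Let $T$ be the quotient of $CH_1(Q)$ by the subgroup in the statement. Over a multiquadratic extension which splits $q$, the group $CH_1$ is generated by lines. Hence $T$ is killed by a power of 2. Let $\Gamma\subset Q$ be an integral curve. The field $k(\Gamma)$ has even degree over some subfield $k(t)$. By (\ref{sylow}), there exist smooth projective curves $\Gamma'$ and $\Gamma_0$, a morphism $\Gamma'\to\Gamma$ of odd degree and a double cover $\Gamma'\to\Gamma_0$ whose general fibre maps to two distinct points of $Q$. The lines joining these pairs of points form a $\PP^1$-bundle $P\to\Gamma_0$ with a morphism $\phi:P\to\PP^{n-1}$. The curve $\Gamma'$ maps birationally onto a bisection $\Gamma''\subset P$.

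Suppose that $\phi(P)\not\subset Q$. Then the divisor $\phi^*(Q)$ is the sum of $\Gamma''$ and of fibres of $P\to\Gamma_0$, and these fibres map to lines on $Q$. Suppose that $\phi(P)\subset Q$. Then $c_1(\phi^*\OO(2))-[\Gamma'']$ has degree zero on the generic fibre and hence is a sum of classes of fibres. In both cases the intersection class $Q\cdot\phi_*[P]\in CH_1(Q)$ has the same image in $T$ as $\phi_*[\Gamma'']$. The first class is a multiple of $h_1$ and the second is an odd multiple of $[\Gamma]$. Hence $T=0$.

If $j=\dim(Q)-1\geq 2$, then $\Pic(Q)$ is generated by $h_j$. It remains to consider $n=6$ and $j=2$. By (\cite{Sw1}), $K_0(Q)$ is generated by the powers of the class $h$ of a hyperplane section and the image of $K_0(A)$, compatibly with transfers. The group $K_0(A)$ is generated by transfers from the finite extensions which split $E$ and $A$, and over these extensions $q$ is hyperbolic. Hence $K_0(Q)$ is generated by the powers of $h$ and the transfers of planes, lines and points. In a combination of these classes which is supported in codimension 2, the coefficients of $1$ and $h$ are zero. Since $CH^2(Q)$ is isomorphic to the second graded piece of $K_0(Q)$ for the filtration by codimension of support (cf.\ \cite[Example 15.3.6]{Fu}), the lemma follows.
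\end{proof}

By a \emph{quadric fibration} over a curve $C$ we mean the closed subscheme $X$ of a projective bundle over $C$ defined by a quadratic form with values in a line bundle, whose generic fibre is a smooth quadric of positive dimension. We impose no condition on the singular fibres.

\begin{theorem}\label{onecycles}
Let $C$ be a smooth projective geometrically integral curve over a number field and $X\to C$ a quadric fibration. If $j\leq 1$ or $\dim(X)\leq 5$, then $CH_j(X)$ is finitely generated.
\end{theorem}

\begin{proof}
Choose $U\subset C$ such that $X_U$ is defined by a form $q$ as in (\ref{assumptions}). Then $j\leq 1$ or $n\leq 6$. Let $Q$ be the generic fibre. We have an exact sequence
$$\bigoplus_{c\in U}CH_j(X_c)\to CH_j(X_U)\to CH_{j-1}(Q)\to 0,$$
where $c$ runs over the closed points. The last group is finitely generated by F4). The images of the classes $h_j\in CH_j(X_c)$ are obtained from the classes of the points $c$ by pull-back and intersection with hyperplanes. Hence they generate a quotient of $\Pic(U)$, which is finitely generated. By (\ref{generation}), the image of the first map is generated by these classes and the image of $CH_0(Y_{j+1})$. By (\ref{linear}), $CH_j(X_U)$ is finitely generated.

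Let $Q'$ be a smooth quadric over a number field, and suppose that $i\leq 1$ or $\dim(Q')\leq 4$. Then $CH_i(Q')$ is finitely generated. This is clear if $\dim(Q')\leq 0$. Otherwise $CH_i(Q')$ is a quotient of $CH_i(Q'\times\PP^1)$, and we apply the above with $U=C=\PP^1$.

Let $c\in C\setminus U$. Then $X_c$ is a smooth quadric, or a projective space, or the union of a projective space and a vector bundle over a smooth quadric of smaller dimension. Hence $CH_j(X_c)$ is finitely generated. The theorem follows from the localization sequence.
\end{proof}

\begin{cor}\label{finite}
Let $Z$ be a smooth complete intersection of two quadrics over a number field with $\dim(Z)\geq 2$. Then $A_0(Z)$ is finite.
\end{cor}

\begin{proof}
Let $Z\subset\PP^{n-1}$ and let $X$ be the blow-up of $\PP^{n-1}$ along $Z$. The pencil of quadrics through $Z$ makes $X$ a quadric fibration over $\PP^1$. We have $CH_1(X)\simeq\Z\oplus CH_0(Z)$ (\cite[Proposition 6.7]{Fu}). Hence $CH_0(Z)$ is finitely generated by (\ref{onecycles}). Since $Z$ becomes rational over a finite extension, $A_0(Z)$ is torsion.
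\end{proof}

For a real place $v$, let $\tilde H_0(Z(K_v),\Z/2)$ be the kernel of the sum map from $H_0(Z(K_v),\Z/2)$ to $\Z/2$.

\begin{theorem}\label{exact}
Let $Z$ be a smooth complete intersection of two quadrics over a number field $K$ with $\dim(Z)\geq 4$. Then $\rho$ induces an isomorphism
$$A_0(Z)\simeq\bigoplus_{v\ {\rm real}}\tilde H_0(Z(K_v),\Z/2).$$
In particular $A_0(Z)=0$ if $K$ is totally imaginary.
\end{theorem}

\begin{proof}
We have $Z\subset\PP^{n-1}$ with $n\geq 7$. Let $q$ be the generic member of the pencil of quadrics through $Z$. Let $U\subset C=\PP^1$ be as in (\ref{assumptions}) and let $Y\to U$ be the scheme of lines in the fibres. Let $W$ be the Hilbert scheme of subschemes of length 2 of $Z$. It is smooth and projective, and the universal subscheme gives a homomorphism $\gamma:CH_0(W)\to CH_0(Z)$. A line in a member of the pencil which is not contained in $Z$ lies in no other member, and it meets $Z$ in a subscheme of length 2. This gives a generically injective rational map from $Y$ to $W$. Both varieties are irreducible of dimension $2n-6$, and hence the map is birational. Choose $V$ as in (\ref{main}) with a birational morphism $V\to W$. This morphism induces an isomorphism on $CH_0$ and bijections on the sets of real components. By (\ref{main}(1)) for $r=2$, the map $\rho$ is injective on $A_0(W)$.

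Let $z\in A_0(Z)$ with $\rho(z)=0$. By (\ref{moving}(2)), $z=x-x'$ for imaginary points $x$ and $x'$ of the same even degree. By choosing tangent directions at $x$ and $x'$, we get a cycle of degree zero on $W$, supported on imaginary points, whose image under $\gamma$ is $2z$. Hence $2z=0$.

Let $M_0\subset M$ be as in (\ref{sylow}) for $\kappa(x)/K$ and put $a=[M:\kappa(x)]$. The $M$-point of $Z$ given by $x$ and its conjugate over $M_0$ define an $M_0$-point of $W$. Its image $y\in CH_0(W)$ satisfies $\gamma(y)=ax$. In the same way we get $y'$ with $\gamma(y')=a'x'$ and $a'$ odd. The cycle $\xi=a'y-ay'$ has degree zero and $\gamma(\xi)=aa'z$. Let $v$ be a real place of $K$. Since $x$ is imaginary, each $K$-embedding $M_0\to K_v$ gives a pair of conjugate non-real points of $Z_{K_v}$, and the same holds for $x'$. These pairs lie in a single component of $W(K_v)$, since $Z(\C)\setminus Z(K_v)$ is connected. Since $\deg(\xi)=0$, their number, counted with multiplicity, is even. Thus $\rho(\xi)=0$, so that $\xi=0$ and $aa'z=0$. Since $aa'$ is odd, $z=0$.

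We now prove the surjectivity. Let $Y^0\subset Y$ be a dense open set which maps isomorphically onto an open subset of $W$. Let $\Omega_1$ and $\Omega_2$ be components of $Z(K_v)$. Each of them is Zariski dense in $Z$. Hence there are points $y_1,y_2\in Y^0(K_v)$, with distinct images $t_1,t_2\in\mathbb A^1(K_v)$, such that $y_i$ is a pair consisting of a point of $\Omega_1$ and a point of $\Omega_i$. Choose a point $c\in U$ of degree 2 with exactly two real places, both above $v$, which are close to $t_1$ and $t_2$. The form $q_c$ has Witt index at least 2 at these two places. Since $n\geq 7$, the same is true at all the other places. By the Hasse--Minkowski theorem, $\OG(2,q_c)$ has a rational point. Thus it is rational and satisfies weak approximation. Hence there is a $\kappa(c)$-point $y$ of $Y^0$ close to $y_1$ and $y_2$ at the two real places. The cycle $\gamma(y)$ has degree 4, and $\rho(\gamma(y))$ is $[\Omega_1]+[\Omega_2]$ at $v$ and zero at the other real places. In the same way, a general imaginary point of $U$ of degree 2 gives a cycle of degree 4 on $Z$ in the kernel of $\rho$. The difference of these two cycles lies in $A_0(Z)$ and maps to $[\Omega_1]+[\Omega_2]$.
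\end{proof}

\begin{remark}
We do not prove the finite generation of $CH_j(X)$ for $j\geq 2$ and $\dim(X)\geq 6$. This would require, in particular, the finiteness of the torsion in the Chow groups of the generic fibre in codimension at least 4.
\end{remark}

\end{document}
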